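\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}\newcommand{\cF}{\mathcal F}\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathcal M}
\newcommand{\av}[1]{\langle #1\rangle}

\title{A principal series for the Virasoro group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every central charge $c>2$ we construct a family of pairwise inequivalent irreducible unitary representations of the Virasoro group. As $c\to\infty$, they quantize all coadjoint orbits that contain no constant potential. We also prove that finite occupation numbers and a weak form of local normality force the energy to be positive if $1\leq c<24$, and that they fail to do so for every $c\geq25$.
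\end{abstract}

\section{Introduction}

Let $G$ be the simply connected Virasoro group. Its positive energy representations are completely known. The irreducible ones are the unitary highest weight representations \cite{KR,GW}, and Neeb and Salmasian \cite{NS} proved that all others are direct integrals of these. Zellner \cite{Ze} removed the smoothness hypothesis from this classification.

The orbit method predicts many more representations. At nonzero central charge, the coadjoint orbits of $G$ are the orbits of Hill operators $d^2/dy^2-U(y)$, which were classified in \cite{LP,Ki,Se}. Highest weight representations belong to orbits of constant potentials $U$. Infinitely many orbits contain no constant, namely the hyperbolic and the parabolic orbits of winding number $N\geq1$. The problem of quantizing them goes back to Witten \cite{Wi}. They have no point fixed by the rotations, so they are out of reach of the holomorphic induction used in \cite{NS}, and of localization at such points (see \cite{EFP}). We know of no earlier family of unitary representations attached to these orbits.

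In this paper we construct such a family. By Theorem \ref{main1}, for every $c>2$ there are pairwise inequivalent irreducible unitary representations $\pi_{N,q,\theta}$ of $G$, where $N\geq1$, $q\in\R$ and $\theta\in\R/\Z$. The parameters $N$ and $q$ correspond to the winding number and the Floquet exponent, and $\theta$ is a Bloch angle. Every point of every orbit without constants is a classical limit of coherent states in these representations. Conversely, the coherent states of a given $N$ and a given Floquet exponent have no smooth limits with other invariants.

Our second result concerns the boundary of the positive energy theory. Say that a vector $v$ has finite occupation number if $\sum_{n\geq1}n^{-3}\|L_nv\|^2<\infty$. For the canonical commutation relations, the analogous condition characterizes multiples of the Fock representation \cite{Ch}. Theorem \ref{main2} shows that for $G$ the answer depends on $c$. Consider representations in which such vectors are dense and which satisfy a weak local normality condition. If $1\leq c<24$, all of them have positive energy, so that \cite{NS} classifies them. If $c\geq25$, a deformation of $\pi_{N,q,\theta}$ belongs to this class, has energy unbounded below, and quantizes the same orbits.

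Here is an outline of the method. A potential in one of the orbits above has a Floquet solution $\psi$ with $N$ zeros $x_1,\dots,x_N$. The function $\psi'/\psi$ is the sum of $N$ simple poles and a smooth part. We quantize the $x_j$ as particles on the circle and the smooth part as a free current. The residue $a$ of the poles can be chosen freely. Its classical value gives $\pi_{N,q,\theta}$. For irreducibility we recover the $x_j$ from the operators $L_{-n}L_{n+r}$ with $n$ large, and then recover the current between the $x_j$ from the stress tensor. Finite occupation numbers require $a(2k-a)=2$, where $c=1+12k^2$. This is the equation for the screening charges of Liouville theory, and it has real solutions exactly when $c\geq25$. The opposite result for $c<24$ comes from a Hardy inequality.

Several ingredients are known. The oscillator representations of the Virasoro algebra are classical \cite{KR}. Buchholz and Schulz-Mirbach \cite{BS} studied them on the line, which amounts to inserting one fixed pole, and Tanimoto \cite{Ta} studied related representations of the stabilizer of a point. Representations on configuration spaces go back to \cite{VGG}, and other series without positive energy are described in \cite{Ner}. In the physics literature, Gorsky and Johansen \cite{GJ} related the parabolic orbits to particles on the circle, and the poles of $\psi'/\psi$ enter the study of singular Liouville fields \cite{BFP}. That positivity of the energy is a local property is an observation of Weiner \cite{We06}.

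We leave three things open. We do not treat the elliptic orbits of negative energy, we do not decide what happens for $24\leq c<25$, and we do not decompose the deformed representations of Theorem \ref{main2} into irreducible ones.

Section \ref{sec2} fixes notation and proves a lemma on the Fock space. Section \ref{sec3} contains the construction, the classical limit and the computation of the intertwining operators. Section \ref{sec4} deals with finite occupation numbers. The two main theorems are assembled in Section \ref{sec5}.

\section{The Virasoro group and the Fock space}\label{sec2}

Let $S^1=\R/2\pi\Z$ and $e_n(y)=e^{iny}$. We write $\av f$ for the mean value of $f$ and set $f_n:=\av{fe_{-n}}$. An \emph{arc} is a nonempty connected open proper subset of $S^1$, and an \emph{interval} is an arc that is not dense. Inner products $(\cdot,\cdot)$ are linear in the second variable.

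\subsection{Representations and coadjoint orbits}

The Lie algebra of $G$ is $C^\infty(S^1,\R)\oplus\R$, and $\exp(tf)$ covers the flow of $f\partial_y$. A unitary representation $(\pi,\cH)$ is \emph{smooth} if its space $\cH^\infty$ of smooth vectors is dense. We write $\pi(\exp tf)=e^{itL(f)}$, extend $L$ complex linearly on $\cH^\infty$, and set $L_n:=L(e_n)$. The \emph{central charge} is $c$ if
\begin{equation}\label{vir}
[L(f),L(g)]=iL([f,g])+\tfrac{ic}{12}\,\omega(f,g),
\end{equation}
where $[f,g]:=fg'-f'g$ and $\omega(f,g):=\av{f'(g''+g)}$. Thus $[L_m,L_n]=(m-n)L_{m+n}+\frac c{12}(m^3-m)\delta_{m,-n}$. \emph{Positive energy} means $L_0\geq0$. For an arc $I$, let $G_I$ be the subgroup generated by the identity component of the center and by all $\exp f$ with $f\in C_c^\infty(I,\R)$.

For $N\geq1$ and $\nu\in\R$, let $\cO_{N,\nu}$ be the set of $U\in C^\infty(S^1,\R)$ for which $\psi''=U\psi$ has a real solution with exactly $N$ zeros per period and with
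\[
\psi(y+2\pi)=(-1)^Ne^{2\pi\nu}\psi(y).
\]
We identify $U$ with the functional $f\mapsto\frac c6\av{(U+\frac14)f}$. The classification of orbits \cite{LP,Ki,Se,Wi,BFP} gives the following. If $\nu\neq0$, then $\cO_{N,\nu}=\cO_{N,-\nu}$ is a single hyperbolic orbit. The set $\cO_{N,0}$ consists of two parabolic orbits and the orbit of the constant $-N^2/4$. These hyperbolic and parabolic orbits are exactly the orbits that contain no constant.

\subsection{The Fock representation}

Let $\cF$ be the Fock space with vacuum $\Omega$ for $[J_m,J_n]=m\delta_{m,-n}$, where $J_0=0$ and $J_n\Omega=0$ for $n>0$. Set $T_n:=\frac12\sum_m{:}J_mJ_{n-m}{:}$, $J(f):=\sum f_nJ_n$, $T(f):=\sum f_nT_n$ and $W(h):=e^{iJ(h)}$. The $T(f)$ satisfy \eqref{vir} with $c=1$, and
\[
[J(f),J(g)]=i\av{fg'},\qquad [T(f),J(g)]=iJ(fg').
\]
These operators integrate to a smooth unitary representation of $\mathrm{Heis}\rtimes G$, where $\mathrm{Heis}=C^\infty(S^1,\R)\times\R$ is the Heisenberg group. The eigenvectors of $T_0$ are smooth vectors \cite{Se,GW,Ne10}. We call the eigenvalue the \emph{level}.

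For an arc $I$ set $\cB(I):=\{W(h):h\in C_c^\infty(I,\R)\}''$. We use the following standard facts (see \cite{BS}). The $W(h)$ act irreducibly and depend strongly continuously on $h\in H^{1/2}(S^1)$. Algebras of disjoint intervals commute. For an interval $I$, the vector $\Omega$ is cyclic and separating for $\cB(I)$, and the modular group is the one-parameter group of M\"obius transformations preserving $I$.

Fix $k\geq0$ and put $c=1+12k^2$. For $\rho\in C^\infty(I,\R)$ and $f\in C_c^\infty(I,\R)$ define
\[
T^\rho(f):=T(f)+J(\rho f-kf')+\tfrac12\av{f(\rho^2+2k\rho'+k^2)}.
\]
Then $e^{iT^\rho(f)}\in\cB(I)$, and
\begin{equation}\label{shift}
W(h)T^\rho(f)W(h)^*=T^{\rho+h'}(f)\qquad\text{for } h\in C^\infty(S^1,\R).
\end{equation}
For $\rho=0$ the same formula, taken on the whole circle, gives the highest weight representation of central charge $c$ and weight $k^2/2$. Its restriction to $G_I$ is equivalent to that of the vacuum representation of central charge $c$, for every interval $I$ \cite{BS,We17}.

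\subsection{A lemma on the stress tensor near a pole}

\begin{lem}\label{pole}
Let $c>2$ and let $I=(y_0,y_1)$ be an interval. Suppose that $\rho(y)-k\cot\frac{y-y_0}2$ extends smoothly to $\overline I$. Then the operators $e^{iT^\rho(f)}$, $f\in C_c^\infty(I,\R)$, generate $\cB(I)$.
\end{lem}

\begin{proof}
\textbf{Step 1.} By \eqref{shift} we may assume that $\rho=k\cot\frac{y-y_0}2$. The coordinate $r=-\cot\frac{y-y_0}2$ identifies $S^1\setminus\{y_0\}$ with $\R$, and $I$ with a half-line. If $f\partial_y=F\partial_r$, then $\rho f-kf'=-k\,dF/dr$. Up to a scalar, $T^\rho(f)$ is therefore the operator $T(F)-kJ(F')$ on the line. For an open set $O\subseteq\R$, let $\cA(O)\subseteq\cB(O)$ be generated by the exponentials of these operators with $F\in C_c^\infty(O,\R)$. The family $\cA$ is covariant under translations and dilations.

Let $Q$ be the projection onto $\overline{\cA(\R)\Omega}$. It commutes with translations and dilations. The generator $\mathsf P$ of the translations is positive, so the Reeh--Schlieder argument shows that $\cA(O)\Omega$ is dense in $Q\cF$ for every half-line $O$. The modular group of $\cB(O)$ consists of dilations and preserves $\cA(O)$. By Takesaki's theorem \cite{Tak}, there is a conditional expectation $E_O:\cB(O)\to\cA(O)$ with $QbQ=E_O(b)Q$. Consequently,
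\begin{equation}\label{loc}
[QW(f_1)Q,\,QW(f_2)Q]=0
\end{equation}
if $f_1$ and $f_2$ are supported in disjoint half-lines. It suffices to prove $Q=1$, for then $E_O$ is the identity.

\textbf{Step 2.} Write $f(r)=\int\widehat f(p)e^{ipr}dp$. Then $\cF=\bigoplus_nL^2_{\rm sym}(\R_+^n)$, and $\mathsf P$ is multiplication by $p_1+\dots+p_n$. Moreover $J(f)=\int\widehat f(p)J_p\,dp$, where for $p>0$ the operator $J_p$ is $\sqrt p$ times the annihilation operator and $J_{-p}=J_p^*$. For a Schwartz function $f$, the operator $J(f)$ is defined on the domain of $\mathsf P$ and preserves $C^\infty(\mathsf P)$.

Disintegrate $\Omega^\perp=\int_{\R_+}^\oplus\cK_p\,dp$ with respect to $\mathsf P$. The $n$-particle part of $\cK_p$ consists of the symmetric functions on the simplex $p_1+\dots+p_n=p$ that are square integrable for $dp_1\cdots dp_{n-1}$. Dilations identify all the $\cK_p$, and $Q=\int^\oplus Q_p\,dp$, where the $Q_p$ correspond to each other under these identifications. For $\eta\in\cK_p$ and almost every $s\in(0,p)$, define $J_s\eta\in\cK_{p-s}$ by $(J_s\eta)_{n-1}=\sqrt{ns}\,\eta_n(s,\cdot)$ for $n\geq2$. Then
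\begin{equation}\label{part}
\int_0^p(J_s\eta,J_s\eta')\,ds=p\sum_{n\geq2}(\eta_n,\eta'_n).
\end{equation}

Let $j_p\in\cK_p$ be the one-particle vector $\sqrt p$, and let $t_p\in\cK_p$ be the two-particle vector $\sqrt{p_1p_2/2}$. Then $J_sj_p=0$ and $J_st_p=s\,j_{p-s}$. The components in $\cK_p$ of $J(f)\Omega$ and of $(T(F)-kJ(F'))\Omega$ are $\widehat f(-p)j_p$ and $\widehat F(-p)(t_p+ikp\,j_p)$. Hence
\begin{equation}\label{inQ}
t_1+ik\,j_1\in Q_1\cK_1.
\end{equation}

\textbf{Step 3.} We claim that the function
\[
w(p,p'):=(Q_{p'}j_{p'},\,J_{p-p'}Q_pj_p),\qquad 0<p'<p,
\]
vanishes almost everywhere. It is homogeneous of degree one. By \eqref{part} and $\|j_u\|^2=u$,
\begin{equation}\label{wL2}
\int_0^1|w(1,u)|^2\,\frac{du}u<\infty.
\end{equation}
Extend $w$ by $w(p,p')=\overline{w(p',p)}$ for $0<p<p'$, and by zero if $p$ or $p'$ is negative. For real $f_1$ we then have
\[
(QJ(f_1)\Omega,\,J(f_2)QJ(f_3)\Omega)=\iint\widehat f_1(p')\widehat f_2(p-p')\widehat f_3(-p)\,w(p,p')\,dp\,dp'.
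\]
Differentiating \eqref{loc} shows that this is symmetric in $f_1,f_2$ whenever these are supported in disjoint half-lines. For fixed $f_3$, the antisymmetric part is therefore a tempered distribution supported on the diagonal of $\R^2$. It is annihilated by a power of $r_1-r_2$, so its Fourier transform $\widehat f_3(-p)\bigl(w(p,p')-w(p,p-p')\bigr)$ is a polynomial in $p'$. By homogeneity,
\[
R(u):=w(1,u)-w(1,1-u)
\]
agrees almost everywhere on $\R$ with a polynomial. For $u>1$ we have $R(u)=u\,\overline{w(1,1/u)}$. Thus \eqref{wL2} says that $\int_1^\infty|R(u)|^2u^{-3}du<\infty$, so $R$ is constant. Since $R(1-u)=-R(u)$, we obtain $R=0$, and the claim follows.

\textbf{Step 4.} Put $\xi_p:=(1-Q_p)j_p$, so that $\|\xi_p\|^2=\Gamma p$ for some $\Gamma\geq0$. We have $J_s\xi_1=-J_sQ_1j_1$, and by Step 3 this vector is orthogonal to $Q_{1-s}j_{1-s}$. From \eqref{inQ} and \eqref{part} we get
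\begin{align*}
k\Gamma=|(\xi_1,t_1)|&=\Bigl|\int_0^1s\,(J_s\xi_1,j_{1-s})\,ds\Bigr|=\Bigl|\int_0^1s\,(J_s\xi_1,\xi_{1-s})\,ds\Bigr|\\
&\leq\Gamma^{1/2}\Bigl(\Gamma\int_0^1s^2(1-s)\,ds\Bigr)^{1/2}=\frac\Gamma{\sqrt{12}}.
\end{align*}
As $12k^2>1$, it follows that $\Gamma=0$. Thus $J(f)\Omega\in Q\cF$ for all $f$.

Let $f\in C_c^\infty(\R,\R)$, and let $O$ be a half-line disjoint from its support. For $b\in\cA(O)$ we have $J(f)b\Omega=bJ(f)\Omega\in Q\cF$. Since the vectors $b\Omega$ are dense in $Q\cF$, this gives $QJ(f)\zeta=0$ for all $\zeta\in(1-Q)C^\infty(\mathsf P)$. By symmetry, $J(f)$ preserves $QC^\infty(\mathsf P)$. Hence $Q\cF$ contains all vectors $J(f_1)\cdots J(f_n)\Omega$, and $Q=1$.
\end{proof}

\section{Representations over configuration spaces}\label{sec3}

\subsection{The representations $\pi^a_{N,q,\theta}$}

Fix $N\geq1$ and real numbers $a,q,\theta$. Let $X$ be the manifold of $N$-element subsets $x=\{x_1,\dots,x_N\}$ of $S^1$, with Lebesgue measure. Set $\cH:=L^2(X,\cF)$, which we also regard as a space of symmetric functions on $(S^1)^N$. Let $\cD$ be spanned by the vectors $u\otimes\xi$, where $\xi$ has a definite level and $u\in C_c^\infty(X)$ is supported in a chart on which the points are labelled.

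A vector field $f$ acts on functions of $(x,y)$ by $f\cdot\varphi:=f(y)\partial_y\varphi+\sum_jf(x_j)\partial_j\varphi$, where $\partial_j=\partial/\partial x_j$. Primes denote $y$-derivatives, and $\av\cdot$ is the mean in $y$. Put
\[
\Lambda:=qy+a\sum_j\log\Bigl|\sin\frac{y-x_j}2\Bigr|,\qquad
\rho=\rho_x:=\Lambda'=q+\frac a2\sum_j\mathrm{p.v.}\cot\frac{y-x_j}2 .
\]
Although $\rho$ is only a distribution, the function
\[
Y_f:=f\cdot\Lambda=qf(y)+\frac a2\sum_j\bigl(f(y)-f(x_j)\bigr)\cot\frac{y-x_j}2
\]
is smooth on $(S^1)^N\times S^1$. We define
\begin{align}
\ell(f)&:=i\sum_j\bigl(f(x_j)\partial_j+\tfrac12f'(x_j)\bigr),\qquad \sigma_f:=Y_f-kf',\nonumber\\
t_f&:=\tfrac12\av{\rho Y_f}-k\av{\rho f'}+\tfrac12k^2\av f+\Bigl(\theta-\frac{a^2N}8\Bigr)\sum_jf(x_j),\nonumber\\
L(f)&:=\ell(f)+T(f)+J(\sigma_f)+t_f.\label{Ldef}
\end{align}
The function $t_f$ is smooth on $(S^1)^N$, and $\sigma_f$ and $t_f$ depend continuously on $f$.

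\begin{prp}\label{exist}
There is a smooth unitary representation $\pi^a_{N,q,\theta}$ of $G$ on $\cH$, of central charge $c=1+12k^2$, with the following properties.
\begin{itemize}
\item[\rm(i)] The vectors $W(h)v$, where $h\in C^\infty(S^1,\R)$ and $v\in\cD$, are smooth, and the generators act on them by \eqref{Ldef}.
\item[\rm(ii)] If $I$ is an interval and $f\in C_c^\infty(I,\R)$, then $e^{iL(f)}$ acts over the set $\{x:x\cap\overline I=\varnothing\}$ as the decomposable operator with fibers $e^{iT^{\rho_x}(f)}$.
\end{itemize}
\end{prp}

\begin{proof}
\textbf{Step 1.} The operators $\ell(f)+T(f)$ satisfy \eqref{vir} with $c=1$. Their commutators with $J(\sigma)$ and with a function $t(x)$ are $iJ(f\cdot\sigma)$ and $if\cdot t$. So \eqref{vir} for the operators \eqref{Ldef} follows from the two identities
\begin{align}
f\cdot\sigma_g-g\cdot\sigma_f&=\sigma_{[f,g]},\label{coc1}\\
f\cdot t_g-g\cdot t_f+\av{\sigma_f\sigma_g'}&=t_{[f,g]}+k^2\omega(f,g).\label{coc2}
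\end{align}
The first holds because $f\cdot Y_g-g\cdot Y_f=Y_{[f,g]}$ and $fg''-gf''=[f,g]'$. For the second, differentiate $f\cdot\Lambda=Y_f$ to get $f\cdot\rho+f'\rho=Y_f'$. Hence
\[
f\cdot\av{\rho\varphi}=\av{\rho\,(f\cdot\varphi)}+\av{Y_f'\varphi}
\]
for every smooth $\varphi(x,y)$. It follows that
\[
f\cdot t_g-g\cdot t_f=t_{[f,g]}-\av{Y_fY_g'}-k\av{Y_f'g'-Y_g'f'}-\tfrac12k^2\av{[f,g]}.
\]
On the other hand, $\av{\sigma_f\sigma_g'}=\av{Y_fY_g'}+k\av{Y_f'g'-Y_g'f'}+k^2\av{f'g''}$. Adding the two equations gives \eqref{coc2}.

\textbf{Step 2.} Let $\mathcal N$ be the group of smooth symmetric maps $(S^1)^N\to\mathrm{Heis}$. The group $G$ acts smoothly on $\mathcal N$, through its actions on $(S^1)^N$ and on $\mathrm{Heis}$. The Fr\'echet--Lie group $K:=\mathcal N\rtimes G$ is regular, because $\mathcal N$ is two-step nilpotent, $G$ is regular, and regularity passes to extensions \cite[\S38]{KM}. Denoting the Fock representation of $\mathrm{Heis}\rtimes G$ by $V$, we obtain a unitary representation of $K$ on $\cH$ by
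\[
(\Pi(n,g)v)(x):=\prod_j(g^{-1})'(x_j)^{1/2}\;V(n(x),g)\,v(g^{-1}x).
\]
For the vectors in (i), the right hand side is smooth in $(n,g,x)$, so these vectors are smooth for $\Pi$.

By \eqref{coc1} and \eqref{coc2}, the map $f\mapsto(\sigma_f,t_f,f)$ extends to a continuous Lie algebra homomorphism from the Lie algebra of $G$ to that of $K$. Since $G$ is simply connected and $K$ is regular, it integrates to a smooth homomorphism $G\to K$ \cite[Thm III.1.5]{Ne06}. Its composition with $\Pi$ is the required representation. In the situation of (ii), the flow of $f$ fixes $x$, we have $Y_f=\rho_xf$, and $T(f)+J(\sigma_f)+t_f=T^{\rho_x}(f)$. This proves (ii).
\end{proof}

From now on we write $z_j:=e^{ix_j}$, $s_n:=\sum_jz_j^n$ and
\[
\delta:=\frac{a(2k-a)}4-\frac12,\qquad
C_j:=\theta+\frac{iaq}2+\frac{ia^2}4\sum_{l\neq j}\cot\frac{x_j-x_l}2 .
\]

\begin{lem}\label{modes}
For $n\geq1$ we have
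\begin{align}
L_n&=\sum_jz_j^n(i\partial_j+n\delta+C_j)+T_n+\Bigl(q+\frac{iaN}2-ikn\Bigr)J_n+ia\sum_{m=1}^{n-1}s_{n-m}J_m,\label{Ln}\\
L_0&=\sum_j(i\partial_j+\theta)+T_0+\frac{q^2+k^2}2-\frac{a^2N^2}8.\label{L0}
\end{align}
In particular, $L_0$ is bounded neither above nor below. If $v\in\cD$, then for all large $n$
\begin{equation}\label{asym}
L_nv=\sum_jz_j^n(n\delta+D_j)v,\qquad D_j:=i\partial_j+C_j+ia\sum_{m\geq1}z_j^{-m}J_m.
\end{equation}
\end{lem}

\begin{proof}
Summing a geometric series gives
\[
Y_{e_n}=\Bigl(q+\frac{iaN}2\Bigr)e_n+ia\sum_{m=1}^{n-1}s_{n-m}e_m+\frac{ia}2s_n .
\]
Also $\av\rho=q$, and $\av{\rho e_m}=\frac{ia}2s_m$ for $m>0$. Therefore
\[
t_{e_n}=\Bigl(\theta+\frac{iaq}2-\frac{a^2N}4+\frac{kan}2\Bigr)s_n-\frac{a^2}4\sum_{m=1}^{n-1}s_ms_{n-m}.
\]
Now use $\ell(e_n)=\sum_jz_j^n(i\partial_j-\frac n2)$ and
\[
\sum_{m=1}^{n-1}s_ms_{n-m}=(n-N)s_n-i\sum_jz_j^n\sum_{l\neq j}\cot\frac{x_j-x_l}2
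\]
to obtain \eqref{Ln}. Formula \eqref{L0} follows from $Y_1=q$. Finally, $T_n$ and $J_n$ annihilate all vectors of level less than $n$, which gives \eqref{asym}.
\end{proof}

\subsection{Coherent states}

Fix $N$ and $\nu\in\R$. Let $\cM$ be the set of triples $\mathbf m=(x,\eta,h)$, where $x\in X$, $\eta=(\eta_j)$ is a cotangent vector at $x$, and $h\in C^\infty(S^1,\R)$. Let $\rho^\circ$ and $Y_f^\circ$ denote $\rho$ and $Y_f$ for the parameters $q=\nu$ and $a=1$. Define a distribution $\mu_{\mathbf m}$ by
\[
\mu_{\mathbf m}(f):=\sum_j\Bigl(\eta_j-\frac N4\Bigr)f(x_j)+\av{fh'^2}+\av{(2h'+\rho^\circ)Y_f^\circ}-\av{(h'+\rho^\circ)f'}+\tfrac14\av f.
\]
This is the classical symbol of $L(f)/2k^2$. More precisely, $2k^2\mu_{\mathbf m}(f)$ arises from \eqref{Ldef}, with $a=2k$, $q=2k\nu$ and $\theta=0$, by the substitutions
\[
\ell(f)\mapsto2k^2\sum_j\eta_jf(x_j),\qquad J(g)\mapsto2k\av{h'g},\qquad T(f)\mapsto2k^2\av{fh'^2}.
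\]

\begin{lem}\label{class}
A smooth potential $U$ lies in $\cO_{N,\nu}$ if and only if there is an $\mathbf m\in\cM$ with $\mu_{\mathbf m}(f)=\av{(U+\frac14)f}$ for all $f$.
\end{lem}

\begin{proof}
Put $\psi_{\mathbf m}(y):=e^{\nu y+h(y)}\prod_j\sin\frac{y-x_j}2$ and $R:=\psi_{\mathbf m}'/\psi_{\mathbf m}=h'+\rho^\circ$. If $f$ vanishes at all the $x_j$, then $Y_f^\circ=f\rho^\circ$, and
\begin{equation}\label{ricc}
\mu_{\mathbf m}(f)-\tfrac14\av f=\mathrm{p.v.}\av{fR^2-f'R}=\mathrm{p.v.}\av{f\,\psi_{\mathbf m}''/\psi_{\mathbf m}}.
\end{equation}
The boundary terms in this integration by parts cancel, because $fR$ is continuous. So if $\mu_{\mathbf m}$ is given by $U$, then $\psi_{\mathbf m}''=U\psi_{\mathbf m}$ and $U\in\cO_{N,\nu}$.

Conversely, let $U\in\cO_{N,\nu}$. Its Floquet solution has simple zeros, so it equals $\pm\psi_{\mathbf m}$ for suitable $x$ and $h$. By \eqref{ricc}, the functional $\mu_{\mathbf m}(f)-\av{(U+\frac14)f}$ is a real linear combination of the values $f(x_j)$. It vanishes for exactly one choice of $\eta$.
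\end{proof}

Fix a unit vector $\chi\in C_c^\infty(\R^N)$. For $\mathbf m=(x^\circ,\eta,h)$ and large $k$, the \emph{coherent state} at $\mathbf m$ is the unit vector
\[
v_k(x):=k^{N/2}\chi\bigl(k(x-x^\circ)\bigr)\,e^{-2ik^2\sum_j\eta_jx_j}\;W(-2kh)\Omega .
\]

\begin{prp}\label{coh}
Let $k\to\infty$, with $q=2k\nu$, $a=2k+O(1/k)$ and $\theta$ fixed.
\begin{itemize}
\item[\rm(i)] For every smooth $f$ we have $\|(L(f)-2k^2\mu_{\mathbf m}(f))v_k\|=O(k)$.
\item[\rm(ii)] If $\mu_{\mathbf m}$ is smooth, then $\sup_{n\geq0}\|(L_n-n\delta s_n-2k^2\mu_{\mathbf m}(e_n))v_k\|=O(k)$.
\end{itemize}
\end{prp}

\begin{proof}
Put $\gamma_m:=\av{h'e_m}$ and $\mu_n(x):=\mu_{(x,\eta,h)}(e_n)$. The computation in Lemma \ref{modes} gives, for $n\geq1$,
\begin{equation}\label{mun}
\mu_n(x)=\sum_jz_j^nd_j(x)+\varepsilon_n(x),
\end{equation}
where
\begin{align*}
d_j&=\eta_j+i\nu+\frac i2\sum_{l\neq j}\cot\frac{x_j-x_l}2+2i\sum_{m\geq1}z_j^{-m}\gamma_m,\\
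\varepsilon_n&=\av{h'^2e_n}+(2\nu+iN-in)\gamma_n-2i\sum_{m\geq n}s_{n-m}\gamma_m .
\end{align*}
The functions $\varepsilon_n$ and their first derivatives decrease rapidly in $n$.

We have $J_mv_k=2k\gamma_mv_k$ for $m>0$, and $i\partial_jv_k=2k^2\eta_jv_k+O(k)$. Moreover,
\[
W(2kh)T_nW(-2kh)\Omega=2k^2\av{h'^2e_n}\Omega+2kJ(h'e_n)\Omega\qquad(n\geq0),
\]
and $\|J(h'e_n)\Omega\|$ is bounded for $n\geq0$. Inserting these relations into \eqref{Ln} and \eqref{L0}, we find
\begin{equation}\label{unif}
\sup_{n\geq0}\bigl\|(L_n-n\delta s_n-2k^2\mu_n(x))v_k\bigr\|=O(k).
\end{equation}

On the support of $v_k$ we have $|x-x^\circ|=O(1/k)$, and hence $|\mu_n(x)-\mu_n(x^\circ)|=O((1+n)/k)$. Since $\delta$ is bounded, $B_n:=L_n-2k^2\mu_n(x^\circ)$ satisfies $\|B_nv_k\|=O(k(1+n))$ for $n\geq0$. Also
\[
\|B_{-n}v_k\|^2=\|B_nv_k\|^2+2n(v_k,L_0v_k)+\tfrac c{12}(n^3-n)=O\bigl(k^2(1+n)^3\bigr).
\]
Summing over the Fourier modes of $f$ proves (i).

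If $\mu_{\mathbf m}$ is smooth, then $\mu_n(x^\circ)\to0$. The $z_j$ are distinct, so \eqref{mun} forces $d_j(x^\circ)=0$ for all $j$. Hence $|\mu_n(x)-\mu_n(x^\circ)|=O(|x-x^\circ|)$ uniformly in $n$, and (ii) follows from \eqref{unif}.
\end{proof}

\subsection{Intertwining operators}

\begin{lem}\label{pos}
For $r,r'\in\Z$ and $v\in\cD$, the vectors
\[
A_M^{r,r'}v:=\frac1M\sum_{M<n\leq2M}n^{-2}L_{-n-r'}L_{n+r}v
\]
converge weakly to $\delta^2s_{r-r'}v$ as $M\to\infty$.
\end{lem}

\begin{proof}
Let $v'\in\cD$. By \eqref{asym} and the Riemann--Lebesgue lemma,
\[
n^{-2}(L_{n+r'}v',L_{n+r}v)=\delta^2(s_{n+r'}v',s_{n+r}v)+O(1/n)\longrightarrow\delta^2(v',s_{r-r'}v).
\]
It remains to show that $A_M^{r,r'}v$ is bounded. By \eqref{asym}, this vector is a sum of a fixed number of terms
\[
\frac1M\sum_nb_nL_{-n}(z_j^nw),
\]
where $n$ runs over $M$ integers of size comparable to $M$, $b_n=O(1/M)$, and $w=u\otimes\xi\in\cD$ does not depend on $M$.

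The operator $L_{-n}$ is the formal adjoint of \eqref{Ln}. The adjoint of the first sum in \eqref{Ln} maps $z_j^nw$ to a vector of norm $O(n)$. So does the adjoint of the last sum, because the vectors $J_{-m}\xi$ are mutually orthogonal and have norm $O(\sqrt m)$. These two parts contribute $O(1)$. The two remaining terms produce a vector of norm $O(n^{3/2})$ whose level exceeds that of $\xi$ by exactly $n$. For distinct $n$ these vectors are orthogonal, so their contribution is $O\bigl(M^{-2}(M\cdot M^3)^{1/2}\bigr)=O(1)$.
\end{proof}

\begin{prp}\label{inter}
Let $c>2$ and $a=2k$. The space of bounded intertwining operators from $\pi^a_{N,q,\theta}$ to $\pi^a_{N',q',\theta'}$ is one-dimensional if $N=N'$, $q=q'$ and $\theta-\theta'\in\Z$. Otherwise it is zero.
\end{prp}

\begin{proof}
Let $S\neq0$ be an intertwining operator. It maps smooth vectors to smooth vectors and commutes with the $L_n$.

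\textbf{Step 1.} Both representations have $\delta=-\frac12$. For $v$ and $v'$ in the respective spaces $\cD$,
\[
(S^*v',A_M^{r,0}v)=(A_M^{0,r}v',Sv).
\]
By Lemma \ref{pos} we obtain $Ss_r=s_rS$ for all $r\in\Z$. The case $r=0$ gives $N=N'$. The power sums $s_r$ separate the points of $X$, so they generate $L^\infty(X)$. Therefore $S=\int^\oplus S(x)\,dx$ is decomposable.

\textbf{Step 2.} Apply Proposition \ref{exist}(ii) to the intervals with rational endpoints and to countable dense sets of functions on them. We find that for almost every $x$,
\[
S(x)\,e^{iT^{\rho_x}(f)}=e^{iT^{\rho_x+q'-q}(f)}\,S(x)
\]
for all real $f$ supported in an arc of $S^1\setminus x$. Fix such an $x$ with $S(x)\neq0$. Let $I=(x_j,y)$ be an interval whose closure contains no other point of $x$, and choose a smooth $h$ with $h'=q'-q$ on $I$. By \eqref{shift}, the operator $W(h)^*S(x)$ commutes with $e^{iT^{\rho_x}(f)}$ for all $f\in C_c^\infty(I,\R)$. Since $a=2k$, Lemma \ref{pole} applies and shows that it commutes with $\cB(I)$. Hence
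\begin{equation}\label{weyl}
S(x)W(g)=e^{i(q'-q)\av g}\,W(g)S(x)
\end{equation}
for $g\in C_c^\infty(I,\R)$, and therefore for all $g\in C_c^\infty(S^1\setminus x,\R)$. These functions are dense in $H^{1/2}(S^1)$, so \eqref{weyl} holds for every smooth $g$. Constant functions $g$ have $W(g)=1$, which gives $q=q'$. Then $S(x)$ commutes with all Weyl operators and is a scalar.

\textbf{Step 3.} Now $S$ is multiplication by a bounded function on $X$, and the generators of the two representations differ by $(\theta'-\theta)\sum_jf(x_j)$. Testing the intertwining relation on vectors $u\otimes\Omega$ gives
\[
\sum_jf(x_j)(i\partial_j+\theta'-\theta)S=0
\]
in the sense of distributions, for all $f$. On the connected set $x_1<\dots<x_N<x_1+2\pi$ in $\R^N$, the function $S$ is therefore a multiple of $e^{i(\theta'-\theta)\sum_jx_j}$. It must be invariant under $(x_1,\dots,x_N)\mapsto(x_2,\dots,x_N,x_1+2\pi)$, so $\theta'-\theta\in\Z$. Conversely, if $\theta'-\theta\in\Z$, then this exponential defines an element of $\mathcal N$ that conjugates one homomorphism $G\to K$ into the other.
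\end{proof}

\section{Representations of Fock type}\label{sec4}

\begin{dfn}
A smooth unitary representation of $G$ is \emph{of Fock type} if the smooth vectors $v$ with $\sum_{n\geq1}n^{-3}\|L_nv\|^2<\infty$ are dense.
\end{dfn}

The weight $n^{-3}$ is the natural one, because the central term of $[L_n,L_{-n}]$ has size $n^3$. The sum thus plays the role of the expectation of a number operator.

\subsection{Covariant spectral measures}

\begin{prp}\label{hardy}
Let $(\pi,\cH)$ be of Fock type, with central charge $c<24$. Let $\mathrm E$ be a projection-valued measure on an arc $I$, where $\mathrm E(I)=1$ is not required. If $\pi(g)\mathrm E(\Delta)\pi(g)^{-1}=\mathrm E(g\Delta)$ for all $g\in G_I$ and all Borel sets $\Delta\subseteq I$, then $\mathrm E=0$.
\end{prp}

\begin{proof}
Write $\mathrm E(\varphi):=\int\varphi\,d\mathrm E$ for $\varphi\in C_c^\infty(I)$. Let $\mathcal E$ be the span of $\cH^\infty$ and of the spaces $\mathrm E(\varphi)\cH^\infty$. By covariance, $\mathcal E$ is invariant under $L(f)$ for $f\in C_c^\infty(I)$. On $\mathcal E$ we have \eqref{vir} and
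\begin{equation}\label{LE}
[L(f),\mathrm E(\varphi)]=i\,\mathrm E(f\varphi').
\end{equation}
Fix real $\varphi,\chi\in C_c^\infty(I)$ with $\chi=1$ near the support of $\varphi$. Fix also a smooth vector $v$ with $\sum n^{-3}\|L_nv\|^2<\infty$.

\textbf{Step 1.} The Cauchy--Schwarz inequality gives $\sum_{n=1}^M\|L_nv\|=o(M^2)$. For smooth $f$ we have $L(fe_n)v=\sum_lf_lL_{n+l}v$, where $\|L_jv\|$ grows at most polynomially in $|j|$. By dominated convergence in $l$,
\begin{equation}\label{small}
\sum_{n=0}^M\|L(fe_n)v\|=o(M^2).
\end{equation}

\textbf{Step 2.} Let $B\in C_c^\infty((0,\infty),\R)$, extended by zero to $\R$, and put
\[
b_n:=\frac1M\Bigl(B\Bigl(\frac{n+1}M\Bigr)-B\Bigl(\frac nM\Bigr)\Bigr).
\]
Then $\sum b_n=0$ and $b_n=O(M^{-2})$, and $b_n$ vanishes unless $0\leq n\leq CM$. Define
\[
A:=\sum_nb_n\mathrm E(\varphi e_{-n})L(\chi e_n),\qquad A':=\sum_nb_n\mathrm E(\varphi e_n)L(\chi e_{-n}).
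\]
By \eqref{LE} and $\sum b_n=0$, both operators commute with every $\mathrm E(\psi)$. The formal adjoint of $A$ is $A^\dagger=A'-(\sum nb_n)\mathrm E(\varphi)$. Hence
\begin{align*}
[A,A^\dagger]&=\sum_{m,n}b_mb_n\,\mathrm E(\varphi^2e_{n-m})\,[L(\chi e_m),L(\chi e_{-n})]\\
&=\sum_r\beta_r\,\mathrm E(\varphi^2e_{-r})L(\chi^2e_r)+\frac c{12}\,\mathrm E(\varphi^2\kappa_M),
\end{align*}
where
\[
\beta_r:=\sum_{m-n=r}(m+n)b_mb_n,\qquad
\kappa_M(x):=\sum_j(j^3-j)\Bigl|\sum_lb_{j-l}\chi_le^{ilx}\Bigr|^2 .
\]
We have $\beta_r=\beta_{-r}=O(M^{-2})$, and $\beta_r=0$ for $|r|>CM$. We will let $M\to\infty$ in the inequality
\begin{equation}\label{ineq}
0\leq\|A^\dagger v\|^2=\|Av\|^2+(v,[A,A^\dagger]v).
\end{equation}

\textbf{Step 3.} By \eqref{small}, $\|Av\|\to0$, and the terms with $r\geq0$ contribute $o(1)$ to \eqref{ineq}. For the other terms we use \eqref{LE} in the form
\[
\mathrm E(\varphi^2e_r)L(\chi^2e_{-r})=L(\chi^2e_{-r})\mathrm E(\varphi^2e_r)+r\,\mathrm E(\varphi^2)-i\,\mathrm E((\varphi^2)'),\qquad r>0.
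\]
The first summand contributes $o(1)$ by \eqref{small}, after moving $L$ to the left vector. The third contributes $O(1/M)$. The second contributes $\|\mathrm E(\varphi)v\|^2$ times
\[
\sum_{m>n}(m^2-n^2)b_mb_n\longrightarrow\iint_{t>u}(t^2-u^2)B'(t)B'(u)\,dt\,du=-2\int tB(t)^2\,dt.
\]

For the central term, note that $b_{j-l}-b_j=O(|l|M^{-3})$. Therefore
\[
\Bigl(\sum_j(1+|j|)^3|b_{j-l}-b_j|^2\Bigr)^{1/2}=O\bigl((1+|l|)^{5/2}M^{-1}\bigr).
\]
The $\chi_l$ decrease rapidly, and $\sum_l\chi_le^{ilx}=1$ on the support of $\varphi$. It follows that $\kappa_M\to\int t^3B'(t)^2dt$ uniformly on that support. Thus \eqref{ineq} becomes
\[
\Bigl(\frac c{12}\int t^3B'^2\,dt-2\int tB^2\,dt\Bigr)\|\mathrm E(\varphi)v\|^2\geq0 .
\]

Take $B(t)=t^{-1}\zeta(\log t)$ with $\zeta\in C_c^\infty(\R,\R)$. The bracket equals $\frac c{12}\int\zeta'^2+(\frac c{12}-2)\int\zeta^2$. Since $c<24$, it is negative for slowly varying $\zeta$. Hence $\mathrm E(\varphi)v=0$. As $\varphi$ is arbitrary and the vectors $v$ are dense, $\mathrm E=0$.
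\end{proof}

\begin{rmk}
The position of the first point of a configuration in $S^1\setminus\{y_0\}$ is covariant in the above sense. So for $c<24$, no nonzero representation with a system of imprimitivity over a space of $N$-point configurations, $N\geq1$, is of Fock type, whatever the fiber.
\end{rmk}

\subsection{Local normality}

Let $(\pi,\cH)$ be a smooth unitary representation of central charge $c\geq1$, and let $\pi_0$ be the vacuum representation with the same $c$. For an interval $I$, let $Z(I)$ be the projection onto the closed span of the ranges of all bounded $G_I$-intertwining operators from $\pi_0$ to $\pi$. Directly from the definition,
\begin{equation}\label{Z}
Z(I')\leq Z(I)\ \text{ if } I\subseteq I',\qquad\pi(g)Z(I)\pi(g)^{-1}=Z(gI)\ \text{ for } g\in G.
\end{equation}

\begin{dfn}
We call $\pi$ \emph{weakly normal} if the subspaces $Z(I)\cH$ together span a dense subspace of $\cH$.
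\end{dfn}

Positive energy representations are of Fock type, since vectors of bounded energy are annihilated by $L_n$ for large $n$. They are also weakly normal, with $Z(I)=1$, by \cite{NS} and \cite{We17}.

\begin{prp}\label{nogo}
Let $1\leq c<24$. If $\pi$ is of Fock type and weakly normal, then $\pi$ has positive energy.
\end{prp}

\begin{proof}
Fix $y_0$. By \eqref{Z}, the projections $Z_y:=Z((y_0,y))$ decrease as $y$ runs through the arc $I=(y_0,y_0+2\pi)$. The formula $\mathrm E((y,y'])=Z_{y+}-Z_{y'+}$ defines a projection-valued measure on $I$, which is covariant under $G_I$. It vanishes by Proposition \ref{hardy}, so $Z_y$ does not depend on $y$. The same argument applies to the left endpoint. Hence the projection $Z(\cdot)$ is the same for all intervals, and by weak normality it equals $1$.

If $f\geq0$ is smooth and supported in an interval, then $L(f)$ is bounded below in $\pi_0$ \cite{FH,We06}. Since $Z(\cdot)=1$, it has the same lower bound in $\pi$. The constant function $1$ is a sum of two such functions, so $\lambda:=\inf\operatorname{Spec}L_0$ is finite.

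Suppose that $\lambda<0$. By \cite[\S3.5]{NS}, there is a smooth vector $v\neq0$ whose $L_0$-spectrum lies in the open interval $(\lambda-\frac12,\min(\lambda+\frac12,0))$, and $L_1$ lowers the spectrum by one. Thus $L_1v=0$, and $\|L_{-1}v\|^2=2(v,L_0v)<0$, which is absurd.
\end{proof}

\begin{prp}\label{fock}
Every $\pi^a_{N,q,\theta}$ is weakly normal. If $a(2k-a)=2$, then $\sup_{n\geq1}\|L_nv\|<\infty$ for every $v\in\cD$, and $\pi^a_{N,q,\theta}$ is of Fock type.
\end{prp}

\begin{proof}
Let $I$ and $I'$ be intervals with $\overline I\subseteq I'$, and let $\chi\in C_c^\infty(I',\R)$ equal $1$ on $I$. Let $X'$ be the set of configurations that do not meet $\overline{I'}$. For $x\in X'$, the function $h_x:=\chi\Lambda(x,\cdot)$ is smooth on $S^1$ and satisfies $h_x'=\rho_x$ on $I$. By Proposition \ref{exist}(ii) and \eqref{shift}, the decomposable operator with fibers $W(h_x)$ identifies the action of $G_I$ on $L^2(X',\cF)$ with a multiple of the action generated by the operators $T^0(f)$. The latter action is equivalent to $\pi_0|_{G_I}$. Hence $L^2(X',\cF)\subseteq Z(I)\cH$. Countably many such sets $X'$ cover $X$, which proves the first statement.

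The equation $a(2k-a)=2$ means that $\delta=0$, so the second statement follows from \eqref{asym}.
\end{proof}

\section{The principal series}\label{sec5}

For $c=1+12k^2$ with $k>0$, set $\pi_{N,q,\theta}:=\pi^{2k}_{N,q,\theta}$. We can now state the two main results.

\begin{thm}\label{main1}
Let $c>2$.
\begin{itemize}
\item[\rm(i)] The representations $\pi_{N,q,\theta}$, for $N\geq1$, $q\in\R$ and $\theta\in\R/\Z$, are smooth, irreducible and pairwise inequivalent unitary representations of $G$ of central charge $c$. Their energy is bounded neither above nor below.
\item[\rm(ii)] Let $U\in\cO_{N,\nu}$. Every potential whose coadjoint orbit contains no constant is of this form. Then the representations $\pi_{N,2k\nu,\theta}$ contain coherent states $v_k$ such that, as $c\to\infty$,
\[
\Bigl\|\Bigl(\frac6c\,L(f)-\av{(U+\tfrac14)f}\Bigr)v_k\Bigr\|=O(c^{-1/2})\qquad\text{for every } f\in C^\infty(S^1).
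\]
Conversely, every smooth potential that is in this sense a limit of coherent states of the representations $\pi_{N,2k\nu,\theta}$ lies in $\cO_{N,\nu}$.
\end{itemize}
\end{thm}

\begin{proof}
Part (i) follows from Proposition \ref{exist}, Lemma \ref{modes} and Proposition \ref{inter}. By Proposition \ref{coh}(i), the coherent state at $\mathbf m$ has the limit $\mu_{\mathbf m}$, with an error $O(1/k)$. By Lemma \ref{class}, the smooth potentials among these limits are exactly the elements of $\cO_{N,\nu}$. This proves (ii).
\end{proof}

For fixed $\theta$, a hyperbolic orbit thus receives two representations, one for each of its two Floquet solutions. The two parabolic orbits of winding number $N$ share the representation with $q=0$.

\begin{thm}\label{main2}
Consider the smooth unitary representations of $G$ of central charge $c\geq1$ that are of Fock type and weakly normal.
\begin{itemize}
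\item[\rm(i)] If $c<24$, all of them have positive energy. They are therefore direct integrals of highest weight representations.
\item[\rm(ii)] If $c\geq25$, they include the representations $\pi^a_{N,q,\theta}$ with $a=k+\sqrt{k^2-2}$, whose energy is unbounded below. For $U\in\cO_{N,\nu}$ and $q=2k\nu$, these contain coherent states $v_k$ such that, as $c\to\infty$,
\[
\sup_{n\geq0}\Bigl\|\Bigl(\frac6c\,L_n-\av{(U+\tfrac14)e_n}\Bigr)v_k\Bigr\|=O(c^{-1/2}).
\]
\end{itemize}
\end{thm}

\begin{proof}
Part (i) is Proposition \ref{nogo} combined with the main theorem of \cite{NS}. If $c\geq25$, then $k^2\geq2$. So $a$ is real, $a(2k-a)=2$, and $a=2k+O(1/k)$. Part (ii) now follows from Proposition \ref{fock}, Lemma \ref{modes}, Lemma \ref{class} and Proposition \ref{coh}(ii), in which $\delta=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BFP} J. Balog, L. Feh\'er, L. Palla, \emph{Coadjoint orbits of the Virasoro algebra and the global Liouville equation}, Int. J. Mod. Phys. A 13 (1998).
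\bibitem{BS} D. Buchholz, H. Schulz-Mirbach, \emph{Haag duality in conformal quantum field theory}, Rev. Math. Phys. 2 (1990).
\bibitem{Ch} J. M. Chaiken, \emph{Finite-particle representations and states of the canonical commutation relations}, Ann. Physics 42 (1967).
\bibitem{EFP} L. Eberhardt, D. Fragoso, H. Posthuma, \emph{CFT characters from localization}, arXiv:2609.05211.
\bibitem{FH} C. J. Fewster, S. Hollands, \emph{Quantum energy inequalities in two-dimensional conformal field theory}, Rev. Math. Phys. 17 (2005).
\bibitem{GW} R. Goodman, N. R. Wallach, \emph{Projective unitary positive-energy representations of $\mathrm{Diff}(S^1)$}, J. Funct. Anal. 63 (1985).
\bibitem{GJ} A. Gorsky, A. Johansen, \emph{Liouville theory and special coadjoint Virasoro orbits}, Int. J. Mod. Phys. A 10 (1995).
\bibitem{KR} V. G. Kac, A. K. Raina, \emph{Bombay lectures on highest weight representations of infinite dimensional Lie algebras}, World Scientific, 1987.
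\bibitem{Ki} A. A. Kirillov, \emph{Infinite dimensional Lie groups: their orbits, invariants and representations. The geometry of moments}, Lecture Notes in Math. 970, Springer, 1982.
\bibitem{KM} A. Kriegl, P. W. Michor, \emph{The convenient setting of global analysis}, Amer. Math. Soc., 1997.
\bibitem{LP} V. F. Lazutkin, T. F. Pankratova, \emph{Normal forms and versal deformations for Hill's equation}, Funct. Anal. Appl. 9 (1975).
\bibitem{Ne06} K.-H. Neeb, \emph{Towards a Lie theory of locally convex groups}, Jpn. J. Math. 1 (2006).
\bibitem{Ne10} K.-H. Neeb, \emph{Semibounded representations and invariant cones in infinite dimensional Lie algebras}, Confluentes Math. 2 (2010).
\bibitem{NS} K.-H. Neeb, H. Salmasian, \emph{Classification of positive energy representations of the Virasoro group}, Int. Math. Res. Not. (2015).
\bibitem{Ner} Yu. A. Neretin, \emph{Categories of symmetries and infinite-dimensional groups}, Oxford Univ. Press, 1996.
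\bibitem{Se} G. Segal, \emph{Unitary representations of some infinite dimensional groups}, Comm. Math. Phys. 80 (1981).
\bibitem{Tak} M. Takesaki, \emph{Conditional expectations in von Neumann algebras}, J. Funct. Anal. 9 (1972).
\bibitem{Ta} Y. Tanimoto, \emph{Representation theory of the stabilizer subgroup of the point at infinity in $\mathrm{Diff}(S^1)$}, Internat. J. Math. 21 (2010).
\bibitem{VGG} A. M. Vershik, I. M. Gelfand, M. I. Graev, \emph{Representations of the group of diffeomorphisms}, Russian Math. Surveys 30 (1975).
\bibitem{We06} M. Weiner, \emph{Conformal covariance and positivity of energy in charged sectors}, Comm. Math. Phys. 265 (2006).
\bibitem{We17} M. Weiner, \emph{Local equivalence of representations of $\mathrm{Diff}^+(S^1)$ corresponding to different highest weights}, arXiv:1606.00344.
\bibitem{Wi} E. Witten, \emph{Coadjoint orbits of the Virasoro group}, Comm. Math. Phys. 114 (1988).
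\bibitem{Ze} C. Zellner, \emph{On the existence of regular vectors}, in: Representation theory, current trends and perspectives, Eur. Math. Soc., 2017.
\end{thebibliography}
\end{document}
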